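# Archimedean smooth transfer for the Jacquet–Rallis relative trace formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the smooth transfer conjecture of Jacquet and Rallis for $\mathbb C/\mathbb R$ in every rank, for Lie algebras and for groups. We also prove that regular semisimple orbital integrals are dense among invariant tempered distributions. Finally, we prove the conjectures of Mihatsch, Sankaran and Yang on polynomial type Schwartz functions, and give a closed formula for a transfer of the Gaussian of any signature. The main new tool is a partition of unity in the algebra of invariant differential operators.

## 1. Introduction

### 1.1. The problem

Let $G=\mathrm{GL}_n(\mathbb R)$ act on $X=\mathfrak{gl}_n(\mathbb R)\times\mathbb R^n\times\mathbb R_n$ by $g(x,v,w)=(gxg^{-1},gv,wg^{-1})$. For $p+q=n$, let $V=V_{p,q}$ be $\mathbb C^n$ with the hermitian form $J=\operatorname{diag}(1_p,-1_q)$. Put
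$$G_V=U(V),\qquad X_V=\{(x,u,u^*):x=x^*,\ u\in V\}.$$
The pairs $(G,X)$ and $(G_V,X_V)$ are real forms of $(G_{\mathbb C},X_{\mathbb C})$. We write $(G_\bullet,X_\bullet)$ for any one of them, and $\mathfrak g=\mathfrak{gl}_n(\mathbb C)$. Adding a trivial factor gives $\mathfrak{gl}_{n+1}(\mathbb R)=X\times\mathbb R$ and $\mathfrak u(V\oplus\mathbb C)=i(X_V\times\mathbb R)$.

For $z=(x,v,w)$ put $b_j=wx^jv$ and $\Delta_r=\det(b_{i+j})_{0\le i,j<r}$. The invariant map is
$$\pi(z)=(\operatorname{tr}x,\dots,\operatorname{tr}x^n,b_0,\dots,b_{n-1})\in Q=\mathbb R^{2n}.$$
A superscript rs denotes the regular semisimple locus $\Delta_n\ne0$. The map $X^{\rm rs}\to Q^{\rm rs}$ is a principal $G$-bundle. The map $X_V^{\rm rs}\to Q^{\rm rs}$ is a principal $G_V$-bundle over the set where $(b_{i+j})_{i,j<n}$ has the signature of $V$.

On the linear side put $\eta=\operatorname{sgn}\det$ and $\omega(z)=\operatorname{sgn}\det(v,xv,\dots,x^{n-1}v)$. On the unitary side put $\eta=\omega=1$. The orbital integral of a Schwartz function $f\in\mathcal S(X_\bullet)$ is
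$$O_f(\pi z)=\int_{G_\bullet}(\omega f)(gz)\,dg,$$
extended by zero to $Q^{\rm rs}$. We say that $f\in\mathcal S(X)$ *matches* $(f_V)\in\mathcal S^u:=\bigoplus_V\mathcal S(X_V)$ if $O_f=\sum_VO_{f_V}$.

Jacquet and Rallis [JR] conjectured that every function on either side has a match. The best previous results are as follows.

* W. Zhang [Z] proved the $p$-adic analogue.
* Xue [X] proved that, for $\mathbb C/\mathbb R$, the functions which have a match are dense. The full statement is [X, Conjecture 3.1] and [MSY2, Conjecture 1.1].
* For definite $V$, Beuzart-Plessis, Liu, Zhang and Zhu [BLZZ] transferred algebraic functions on the group. Mihatsch, Sankaran and Yang [MSY1] transferred polynomial multiples of the Gaussian.
* The same three authors [MSY2] proved transfer for polynomial multiples of Gaussians, in both directions, when $n\le2$.

### 1.2. Results

**Theorem A.** *For every $n$, each $f\in\mathcal S(X)$ matches an element of $\mathcal S^u$, and conversely. The same holds for the Lie algebras $\mathfrak{gl}_{n+1}(\mathbb R)$ and $\mathfrak u(V\oplus\mathbb C)$, and for the group version described in §6. These statements also hold with $C_c^\infty$ in place of $\mathcal S$.*

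**Theorem B.** *If $f\in\mathcal S(X_\bullet)$ and $O_f=0$, then every $(G_\bullet,\eta)$-equivariant tempered distribution vanishes on $f$. The same holds in the Lie algebra and group versions.*

Theorem B is the real case of the expected density principle; see [CZ] and [MSY2, §1.3]. The two theorems together show that transfer identifies the spaces of invariant tempered distributions on the two sides.

To state the third result, consider the invariant form and the invariant operators
$$\langle z,z'\rangle=\operatorname{tr}(xx')+wv'+w'v,\qquad \square_0=\tfrac12\sum\partial_{x_{ij}}\partial_{x_{ji}},\qquad \square_1=\sum\partial_{v_i}\partial_{w_i}.$$
Let $\mathfrak A$ be the algebra generated by $\square_0,\square_1$ and the invariant polynomials. Put $\theta(x,v,w)=(x^t,w^t,v^t)$ on $X$, and $\theta z=Jz$ on $X_V$. Write $z=z_++z_-$ with $\theta z_\pm=\pm z_\pm$. The form $\langle z,\theta z\rangle$ is positive definite, and we denote its Laplacian by $\nabla^2$. Set
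$$\varphi_\bullet=e^{-\pi\langle z,\theta z\rangle},\qquad \mathcal P_\bullet=\mathbb C[X_{\mathbb C}]\varphi_\bullet .$$
Let $\overline{\mathcal P}_V=\mathcal P_V/\mathfrak g\mathcal P_V$, and let $\overline{\mathcal P}$ be the $(\mathrm O(n),\eta)$-isotypic part of $\mathcal P/\mathfrak g\mathcal P$.

**Theorem C.** *For every $n$ the following hold.*

1. *$O(\mathcal P)=\bigoplus_VO(\mathcal P_V)$.*
2. *The map $O$ is injective on $\overline{\mathcal P}$ and on each $\overline{\mathcal P}_V$. Each $\overline{\mathcal P}_V$ is a simple $\mathfrak A$-module, generated by $\varphi_V$, and $\overline{\mathcal P}\cong\bigoplus_V\overline{\mathcal P}_V$.*
3. *Let $k=p-q$, and view the skew matrix $x_-$ as a bivector. Define a polynomial on $X$ by*
$$F_{p,q}=x_-^{\wedge\min(p,q)}\wedge v_\pm\wedge x_+v_\pm\wedge\dots\wedge x_+^{|k|-1}v_\pm\in{\textstyle\bigwedge^n}\mathbb R^n=\mathbb R,$$
*where $\pm$ is the sign of $k$ and there are no vector factors if $k=0$. Then $\Phi_{p,q}=(e^{-\nabla^2/8\pi}F_{p,q})\varphi$ matches a nonzero multiple of $\varphi_{V_{p,q}}$, and zero in the other signatures.*

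This proves Conjectures 1.2, 1.7, 4.9 and 4.11 of [MSY2] and answers its Question 4.12. The conventions there differ by a dilation and by trivial one-dimensional factors, each of which contributes a simple module over a Weyl algebra. For $(p,q)=(1,1)$, part (3) gives $(x_{12}-x_{21})\varphi$, the function treated in Part III of [MSY2].

### 1.3. Method

As in [Z], [X] and [BP], we combine descent to smaller rank with Fourier transforms. As in [MSY2], we use invariant differential operators. The new ingredient is a family of identities
$$1=\sum_i\gamma_i\,\Delta_{r_i}^{\,m}\,\gamma_i^{-1}a_i\qquad(m\ge1)$$
on coinvariants. The $\gamma_i$ are Fourier multipliers independent of $m$, and the $a_i$ are invariant differential operators. Induction gives transfer on the sets $\Delta_r\ne0$. Since $m$ may be chosen after any given seminorm, the identities show that transfer is continuous, and not only densely defined.

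Besides standard facts, we use Xue's compatibility of transfer with the Fourier transform and two theorems of Losev. They are stated in §2.

## 2. Preliminaries

### 2.1. Schwartz functions

We use the following facts about Nash manifolds [AG1, AG2, AG3].

* **(S1)** $\mathcal S(Y)$ is a nuclear Fréchet space, and $\mathcal S(Y\times T)=\mathcal S(Y)\hat\otimes\mathcal S(T)$. The functor $\hat\otimes$ is exact on nuclear Fréchet spaces.
* **(S2)** For $U\subset Y$ open and semialgebraic, $\mathcal S(U)$ is the closed subspace of $\mathcal S(Y)$ of functions flat on $Y\setminus U$. Finite open semialgebraic covers admit tempered partitions of unity. Restriction to a closed Nash submanifold is surjective.
* **(S3)** A surjective Nash submersion has Nash sections over a finite open cover. Integration along its fibres is surjective on Schwartz spaces.

Write $\mathcal S(Y)_{H,\eta}$ for the quotient by the *closure* of the span of all $hf-\eta(h)f$. By (S1), this operation commutes with $\hat\otimes\,\mathcal S(T)$.

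**Lemma 2.1.** *Let $Y\to B$ be a Nash principal bundle for a unimodular real algebraic group $H$. Then fibre integration gives $\mathcal S(Y)_H\cong\mathcal S(B)$.*

*Proof.* By (S2) and (S3) we may assume $Y=H\times B$. Uniqueness of Haar measure gives $\mathcal S(H)_H=\mathbb C$. Now tensor with $\mathcal S(B)$. ∎

Put $M=\mathcal S(X)_{G,\eta}$ and $M^u=\bigoplus_V\mathcal S(X_V)_{G_V}$. These are Fréchet spaces, and each $f\mapsto O_f(a)$ is a continuous functional on them. Our core statement is:

> $(\mathrm T_n)$ The map $O$ is injective on $M$ and on $M^u$, and $O(M)=O(M^u)$.

**Lemma 2.2.** *If $(\mathrm T_n)$ holds, then it also holds with $X_\bullet$ replaced by $X_\bullet\times T$, for any Nash manifold $T$ with trivial action.*

*Proof.* By the closed graph theorem, the bijection $M\to M^u$ is a topological isomorphism. Tensor it with $\mathcal S(T)$. By nuclearity, the tensor products of two separating families of continuous functionals separate the points of the completed tensor product. This gives injectivity. ∎

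### 2.2. Operators that preserve matching

Let $\mathbf D$ be the Weyl algebra of $X_{\mathbb C}$. It acts on every $\mathcal S(X_\bullet)$. An invariant operator $D\in\mathbf D^G$ restricts to a differential operator $\bar D$ on $\mathbb C[Q]$, and $O_{Df}=\bar DO_f$ on every side [MSY2, Proposition 2.3]. Indeed, in a local trivialization of $\pi$, the terms containing a derivative along the group integrate to zero. Thus $\mathbf D^G$ preserves matching.

Let $\hat f(z)=\int f(z')e^{2\pi i\langle z,z'\rangle}dz'$, with the self-dual measure.

**Theorem 2.3** (Xue [X, §9]). *There are nonzero constants $c_V$ such that, if $f$ matches $(f_V)$, then $\hat f$ matches $(c_V\hat f_V)$.*

The Fourier transform has order four, so $c_V^4=1$. For $t=(t_0,t_1)\in(i\mathbb R)^2$, let $\gamma_t=\exp(t_0\square_0+t_1\square_1)$. This is the Fourier multiplier by the invariant function $\exp(-2\pi^2t_0\operatorname{tr}x^2-4\pi^2t_1b_0)$. It is therefore an equivariant topological automorphism of each $\mathcal S(X_\bullet)$, and it preserves matching.

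For $P\in\mathbb C[Q]$ put
$$P^{(t)}=\gamma_tP\gamma_t^{-1}=\exp\big(\operatorname{ad}(t_0\square_0+t_1\square_1)\big)P\in\mathbf D^G.$$
The series is finite, so $P^{(t)}\in\mathfrak A$. This operator is the same on all sides.

### 2.3. The reduced algebra

The algebra
$$\mathcal A=\mathbf D^G/(\mathfrak g\mathbf D)^G$$
acts on $M$, on $M^u$ and on each $\overline{\mathcal P}_\bullet$. We have $(\mathfrak g\mathbf D)^G=(\mathbf D\mathfrak g)^G$, because the projection to invariants kills $[\mathfrak g,\mathbf D]$.

Filter $\mathbf D$ by giving degree one to both coordinates and derivatives. Let $x'_{ij},v'_i,w'_i$ be the symbols of $\partial_{x_{ji}},\partial_{w_i},\partial_{v_i}$. The symbols of $\mathfrak g$ are spanned by the entries of
$$\mu(z,z')=[x,x']+vw'-v'w.$$
Hence $R=(\mathbb C[X_{\mathbb C}\times X_{\mathbb C}]/(\mu))^{G_{\mathbb C}}$ surjects onto $\operatorname{gr}\mathcal A$. For homogeneous $P$, the symbol of $P^{(t)}$ is $P(x+t_0x',v+t_1v',w+t_1w')$.

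Let $E=\mathfrak g\oplus\operatorname{Hom}(\mathbb C^n,\mathbb C^r)$, and let $\xi_E$ be the derivative of the action on functions. Losev [L1] studies the quantized Gieseker variety
$$\mathcal A_\lambda(n,r)=\big(D(E)/D(E)\{\xi_E-\lambda\operatorname{tr}\xi:\xi\in\mathfrak g\}\big)^{\mathrm{GL}_n}.$$
It is the algebra of global sections of a quantization of a conical symplectic resolution of dimension $2rn$. We need two results about it.

* $\mathcal A_\lambda(n,r)$ is simple if $\lambda=s/m$ with integers $1\le m\le n$ and $-rm<s<0$ [L1, Theorems 1.1(1) and 1.3(1)]. This is stated there for the traceless version, which differs by a tensor factor $D(\mathbb C)$.
* Every finitely generated module $N$ satisfies $2\dim\operatorname{supp}\operatorname{gr}N\ge\dim\operatorname{supp}\operatorname{gr}(\mathcal A_\lambda(n,r)/\operatorname{Ann}N)$, for good filtrations [L2, Theorems 1.1(2) and 1.3].

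**Theorem 2.4.** *The algebra $\mathcal A$ is simple. Every nonzero finitely generated $\mathcal A$-module $N$ has $\dim\operatorname{supp}\operatorname{gr}N\ge2n$.*

*Proof.* The substitution $v_j\mapsto-\partial_{\tilde w_j}$, $\partial_{v_j}\mapsto\tilde w_j$ is a filtered isomorphism $\mathbf D\cong D(E)$ with $r=2$. It sends $-\sum\xi_{ij}v_j\partial_{v_i}$ to $\sum\xi_{ij}\tilde w_i\partial_{\tilde w_j}+\operatorname{tr}\xi$. Hence $\mathcal A\cong\mathcal A_{-1}(n,2)$, and both results apply. ∎

## 3. An algebraic partition of unity

**Lemma 3.1.** *The algebra $R$ is generated by the coefficients, in $t_0$ and $t_1$, of*
$$\operatorname{tr}(x+t_0x')^j\quad\text{and}\quad(w+t_1w')(x+t_0x')^j(v+t_1v')\qquad(j\ge0).$$
*Consequently $\mathfrak A\to\mathcal A$ is surjective.*

*Proof.* By classical invariant theory, $R$ is generated by the elements $\operatorname{tr}\mathbf m$ and $\tilde w\mathbf m\tilde v$. Here $\mathbf m$ is a word in $x,x'$, while $\tilde v\in\{v,v'\}$ and $\tilde w\in\{w,w'\}$.

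We have $[x,x']=v'w-vw'$. So interchanging adjacent letters changes $\tilde w\mathbf m\tilde v$ by products of such elements with shorter words. It changes $\operatorname{tr}\mathbf m$ by a linear combination of such elements. By induction on the length, we may replace the words by the coefficients of $y^j$, where $y=x+t_0x'$.

Finally, $0=\operatorname{tr}(\mu y^j)=w'y^jv-wy^jv'$. Hence the three coefficients of $(w+t_1w')y^j(v+t_1v')$ in $t_1$ give all four elements $\tilde wy^j\tilde v$.

The listed generators are symbols of elements of $\mathfrak A$, which proves the last assertion. ∎

**Proposition 3.2.** *There are finitely many pairs $(r_i,t^i)$, with $1\le r_i\le n$ and $t^i\in(i\mathbb R)^2$, having the following property. Put $P_i=\Delta_{r_i}$ and $\gamma_i=\gamma_{t^i}$. For every $m\ge1$ there exist $a_i\in\mathbf D^G$ such that*
$$1=\sum_i\gamma_iP_i^m\gamma_i^{-1}a_i\quad\text{in }\mathcal A.\tag{3.1}$$

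*Proof.* Let $I\subset R$ be the ideal generated by the symbols of all the $\Delta_r^{(t)}$. Choose finitely many pairs, including $(1,0)$, whose symbols $\sigma_i$ generate $I$.

We have $\Delta_r\equiv\pm b_{r-1}^r$ modulo $(b_0,\dots,b_{r-2})$. Together with the Cayley–Hamilton theorem, this shows that every $b_j$ lies in the radical of $(\Delta_1,\dots,\Delta_n)$. So the symbol of $b_j^{(t)}$ lies in $\sqrt I$ for all $t\in(i\mathbb R)^2$, and the same is true of its coefficients in $t$.

Fix $m$ and consider the right module
$$N=\mathcal A\Big/\sum_i(\gamma_iP_i^m\gamma_i^{-1})\mathcal A.$$
We must show that $N=0$. Its associated graded module is a quotient of $R/(\sigma_i^m)_i$. In this finitely generated ring, the generators of the second kind in Lemma 3.1 are nilpotent. The ring is therefore finite over the subring generated by those of the first kind. It follows that
$$N=n_1\mathcal B+\dots+n_s\mathcal B$$
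for some $n_j\in N$, where $\mathcal B\subset\mathcal A$ is generated by the $(\operatorname{tr}x^j)^{(t)}$. These operators involve only the variable $x$, so $\mathcal B$ commutes with $b_0=wv$.

The operator $\operatorname{ad}b_0$ is locally nilpotent. Hence, for each $a\in\mathcal A$, we have $ab_0^L\in b_0^m\mathcal A$ for large $L$. Since $(1,0)$ is one of our pairs and $\Delta_1=b_0$, some power $b_0^L$ kills all the $n_j$. It commutes with $\mathcal B$, so it kills $N$.

Now $b_0^L\ne0$ in $\mathcal A$, because it acts nontrivially on orbital integrals. The annihilator of $N$ is thus a nonzero two-sided ideal. Since $\mathcal A$ is simple, $N=0$. ∎

## 4. Descent

Let $\mathcal S_r\subset\mathcal S(X)$ and $\mathcal S_r^u\subset\mathcal S^u$ be the closed subspaces of functions flat along $\Delta_r=0$. The decomposition used below goes back to Rallis and Schiffmann [RS].

**Proposition 4.1.** *Let $1\le r\le n$, and assume $(\mathrm T_{n-r})$. Then $O(\mathcal S_r)=O(\mathcal S_r^u)$. An element of $\mathcal S_r$ or $\mathcal S_r^u$ with zero orbital integrals has zero image in $M$ or $M^u$.*

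*Proof.* If $\Delta_r(z)\ne0$, then $\mathbb C^n=W_1\oplus W_2$, where
$$W_1=\operatorname{span}(x^jv:j<r),\qquad W_2=\bigcap_{j<r}\ker(wx^j).$$
In this decomposition,
$$z=\iota(z_1,z_2):=\left(\begin{pmatrix}x_1&\check v\,w_2\\ v_2\check w&x_2\end{pmatrix},\begin{pmatrix}v_1\\0\end{pmatrix},(w_1,0)\right).$$
Here $z_1=(x_1,v_1,w_1)$ is regular semisimple of rank $r$, and $z_2=(x_2,v_2,w_2)$ has rank $n-r$. The vectors $\check v,\check w$ are determined by
$$\check wx_1^jv_1=w_1x_1^j\check v=\delta_{j,r-1}\qquad(0\le j<r).$$
Conversely, every such pair $(z_1,z_2)$ gives a point with $\Delta_r\ne0$ and with this decomposition.

Triangular elimination shows that $\det(v,\dots,x^{n-1}v)$ is the product of the corresponding determinants for $z_1$ and $z_2$. The same holds for $w$. Thus $z$ is regular semisimple exactly when $z_2$ is, and then $\omega(z)=\omega(z_1)\omega(z_2)$.

The construction is $G_{\mathbb C}$-equivariant, and regular semisimple points with equal invariants are $G_{\mathbb C}$-conjugate. So $\pi(z)\mapsto(\pi(z_1),\pi(z_2))$ is a well-defined surjection
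$$\kappa:Q^{\rm rs}\cap\{\Delta_r\ne0\}\longrightarrow Q_r^{\rm rs}\times Q_{n-r}^{\rm rs},$$
and it is the same on all sides. The subscripts indicate the rank.

For $z\in X$ the decomposition is real, and all such decompositions are $G$-conjugate. For $z\in X_V$ it is orthogonal. By Witt's theorem its $G_V$-orbit is then determined by the signature of $W_1$.

Fix one decomposition. Let $H_1\times H_2\subset G_\bullet$ be its stabilizer, and let $X_1,X_2$ be the real spaces attached to $W_1,W_2$. Let $U$ be the corresponding open and closed part of $X_\bullet\cap\{\Delta_r\ne0\}$. The group $G_\bullet\times H_1\times H_2$ acts on $Y=G_\bullet\times X_1^{\rm rs}\times X_2$ by
$$(g_0,h_1,h_2)(g,z_1,z_2)=(g_0g(h_1,h_2)^{-1},h_1z_1,h_2z_2).$$
Consider the maps
$$\alpha(g,z_1,z_2)=g\,\iota(z_1,z_2)\in U,\qquad \beta(g,z_1,z_2)=(\pi z_1,z_2)\in\pi(X_1^{\rm rs})\times X_2 .$$
They are principal bundles for $H_1\times H_2$ and $G_\bullet\times H_1$ respectively. The locally constant sign $\epsilon=\eta(g)\omega(z_1)$ transforms by $\eta(g_0)\eta(h_2)$. Applying Lemma 2.1 twice, we obtain
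$$\mathcal S(U)_{G_\bullet,\eta}\cong\mathcal S\big(\pi(X_1^{\rm rs})\times X_2\big)_{H_2,\eta},\qquad \alpha_*F\longleftrightarrow\beta_*(\epsilon F).$$
This isomorphism respects orbital integrals via $\kappa$. Indeed, both are integrals of $\epsilon\,\omega(z_2)F$ over an orbit of $G_\bullet\times H_1\times H_2$.

On the unitary side, as $V$ and $W_1$ vary, $(W_1,W_2)$ runs once through all pairs of hermitian spaces of dimensions $r$ and $n-r$. The sets $\pi(X_1^{\rm rs})$ partition $Q_r^{\rm rs}$. So the coinvariants of $\mathcal S_r$ and $\mathcal S_r^u$ become the linear and unitary coinvariants of rank $n-r$, with parameters in $T=Q_r^{\rm rs}$. Lemma 2.2 completes the proof. ∎

## 5. Proof of $(\mathrm T_n)$

The case $n=0$ is trivial. Let $n\ge1$, and assume the statement in smaller ranks. We write $[f]$ for the class of $f$ in $M$ or $M^u$, and use the norms
$$\|f\|_\ell=\sum_{|\alpha|\le\ell}\sup_z\,(1+|z|)^\ell|\partial^\alpha f(z)|.$$

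Choose a smooth function $\chi$ on $\mathbb R$ that vanishes near $0$ and equals $1$ outside $[-1,1]$. Given $\ell$, put
$$m=\ell+1,\qquad\psi_\varepsilon(s)=s^m\chi(s/\varepsilon).$$
All derivatives of order at most $\ell$ of $s^m-\psi_\varepsilon(s)$ are uniformly $O(\varepsilon)$. Hence, for every Schwartz function $h$,
$$\|\psi_\varepsilon(P_i)h-P_i^mh\|_\ell\longrightarrow0\qquad(\varepsilon\to0).\tag{5.1}$$
Take the operators $a_i$ from (3.1) for this $m$. For $f$ on either side, put $f_i=\gamma_i^{-1}a_if$. Then
$$[f]=\sum_i\gamma_i[P_i^mf_i].\tag{5.2}$$
The maps $f\mapsto f_i$ are continuous and preserve matching. The function $\psi_\varepsilon(P_i)f_i$ lies in $\mathcal S_{r_i}$ or $\mathcal S^u_{r_i}$.

**Step 1: injectivity and density.** Let $\nu$ be a continuous seminorm on $M$. Choose $\ell$ and $C$ with $\nu(\gamma_i[h])\le C\|h\|_\ell$ for all $i$ and $h$. By (5.1) and (5.2),
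$$\nu\Big([f]-\sum_i\gamma_i[\psi_\varepsilon(P_i)f_i]\Big)\longrightarrow0.\tag{5.3}$$

Suppose $O_f=0$, that is, $f$ matches zero. Then each $\psi_\varepsilon(P_i)f_i$ matches zero, so its class vanishes by Proposition 4.1. Thus $\nu([f])=0$ for every $\nu$, and $[f]=0$. This proves that $O$ is injective on $M$. The same argument applies to $M^u$.

Let $M_0\subset M$ be the subspace of classes that have a match. By injectivity, matching defines a linear map $\tau:M_0\to M^u$. For arbitrary $f$, the sum in (5.3) lies in $M_0$ by Proposition 4.1. So $M_0$ is dense in $M$.

**Step 2: continuity of $\tau$.** The map $\mathcal S_r\to M^u$, $h\mapsto\tau[h]$, is everywhere defined. Its graph is closed, because orbital integrals are continuous and separate the points of $M^u$. It is therefore continuous.

Let $\nu$ now be a continuous seminorm on $M^u$. Choose $\ell$ and $C$ such that, for all $i$,
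$$\nu(\gamma_i[h^u])\le C\|h^u\|_\ell\quad(h^u\in\mathcal S^u),\qquad \nu(\gamma_i\tau[h])\le C\|h\|_\ell\quad(h\in\mathcal S_{r_i}).$$
This choice does not involve $m$, so we may take $m=\ell+1$ as above.

Suppose that $f$ matches $f^u$. Then $\psi_\varepsilon(P_i)f_i$ matches $\psi_\varepsilon(P_i)f^u_i$. Using (5.2), (5.1) and the two bounds, we get
$$\begin{aligned}\nu(\tau[f])&\le\sum_i\nu(\gamma_i[P_i^mf_i^u])=\sum_i\lim_{\varepsilon\to0}\nu\big(\gamma_i[\psi_\varepsilon(P_i)f_i^u]\big)\\ &\le C\sum_i\lim_{\varepsilon\to0}\|\psi_\varepsilon(P_i)f_i\|_\ell=C\sum_i\|P_i^m\gamma_i^{-1}a_if\|_\ell .\end{aligned}$$
The last expression is a continuous seminorm of $f\in\mathcal S(X)$. The inequality holds for every representative $f$ of a class in $M_0$. Hence $\tau$ is continuous for the topology induced from $M$.

**Step 3: conclusion.** Since $M_0$ is dense and $M^u$ is complete, $\tau$ extends to a continuous map $M\to M^u$. The extension preserves orbital integrals by continuity. Thus $O(M)\subset O(M^u)$. The argument is symmetric in the two sides, so equality holds. ∎

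## 6. Proof of Theorems A and B

The Schwartz statements for $X_\bullet$ are $(\mathrm T_n)$. Those for $\mathfrak x=X_\bullet\times\mathbb R$ follow from Lemma 2.2. In this section $\pi$ also denotes the invariant map of $\mathfrak x$.

**Invariant open sets.** Let $P$ be a real invariant polynomial on $\mathfrak x$, and let $f\in\mathcal S(\{P\ne0\})$. By (S2), $f(z)=F(z,1/P(z))$ for some $F\in\mathcal S(\mathfrak x\times\mathbb R)$. By Lemma 2.2, $F$ has a match $F'$. Then $F'(z,1/P(z))$ is a match of $f$ that is Schwartz on $\{P\ne0\}$.

Theorem B also holds on $\{P\ne0\}$. Indeed, multiplication by $\chi(P/\varepsilon)$ maps $\mathcal S(\mathfrak x)$ continuously and equivariantly to $\mathcal S(\{P\ne0\})$, and $\chi(P/\varepsilon)f\to f$ for $f$ in the latter space.

**Compact supports.** We claim that, for each compact set $\Lambda$ of invariants, there is an open ball $B$ with $\pi^{-1}(\Lambda)\subset G_\bullet B$.

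Let $\mathcal C$ be the closed cone of all $z$ such that $|gz|\ge|z|$ for every $g$. Every orbit closure meets $\mathcal C$. By the real Hilbert–Mumford criterion [Bi], $\pi(z)=0$ implies $0\in\overline{G_\bullet z}$. Hence $\mathcal C\cap\pi^{-1}(0)=\{0\}$. By homogeneity, $\pi|_{\mathcal C}$ is proper, and the claim follows.

Now let $f\in C_c^\infty(\{P\ne0\})$, where $P=1$ is allowed, and let $f'$ be a Schwartz match. Choose a smooth compactly supported function $\phi$ of the invariants, supported in $\{P\neq0\}$ and equal to $1$ on $\pi(\operatorname{supp}f)$. By the claim and (S3),
$$(\phi\circ\pi)(z)f'(z)=\int_{G_\bullet}F(g,g^{-1}z)\,dg$$
for some $F\in\mathcal S(G_\bullet\times B)$. Then $(\phi\circ\pi)\int\eta(g)F(g,\cdot)\,dg$ lies in $C_c^\infty(\{P\ne0\})$ and matches $f$. The same argument applies to $X_\bullet$.

**Groups.** Here $G$ acts by conjugation on $S=\{s\in\mathrm{GL}_{n+1}(\mathbb C):s\bar s=1\}$, and $G_V$ acts by conjugation on $U(V\oplus\mathbb C)$. Regular semisimple elements match if they are $G_{\mathbb C}$-conjugate. The factor $\omega$ is replaced on $S$ by
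$$\Omega(s)=\eta'\big(\det(s)^{-\lfloor(n+1)/2\rfloor}\det(e,se,\dots,s^ne)\big).$$
Here $e$ is the last basis vector, and $\eta'$ is a unitary character of $\mathbb C^\times$ extending the sign character. The convention with row vectors is obtained by transposition.

For $|\xi|=1$, consider the Cayley map $c_\xi(Y)=\xi(Y+i)(Y-i)^{-1}$. On each side it is an equivariant Nash isomorphism from $\{\det(Y^2+1)\ne0\}\subset\mathfrak x$ onto $\{\det(s-\xi)\ne0\}$, and it preserves the matching of elements. For $s=c_\xi(Y)$,
$$\det(e,se,\dots,s^ne)=\mathrm{const}\cdot\det(Y-i)^{-n}\det(v,xv,\dots,x^{n-1}v).$$
So $(\Omega\circ c_\xi)/\omega$ is a function of the characteristic polynomial of $Y$. It is smooth, tempered and of absolute value one on the chart. The preceding paragraphs therefore give both theorems on each chart.

Choose $n+2$ distinct values $\xi_j$. The corresponding charts cover. Put
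$$r_j=\frac{|\det(s-\xi_j)|^2}{\sum_i|\det(s-\xi_i)|^2}.$$
Let $\chi_0\ge0$ be smooth, zero near $0$, and positive on $[1/(n+2),1]$. The functions $\chi_0(r_j)/\sum_i\chi_0(r_i)$ form an invariant tempered partition of unity subordinate to the charts. It is the same on all sides. This completes the proof of Theorems A and B. ∎

The orbital integrals on $\mathrm{GL}_n(\mathbb C)\times\mathrm{GL}_{n+1}(\mathbb C)$ and $U(V)\times U(V\oplus\mathbb C)$ in the trace formula reduce to those above by integration along fibres [Z, §2]. That operation is surjective on $\mathcal S$ and on $C_c^\infty$, so transfer holds for these groups as well.

## 7. Polynomial type functions

Let $K$ be $\mathrm O_n(\mathbb C)$ in the linear case, and $\mathrm{GL}_p(\mathbb C)\times\mathrm{GL}_q(\mathbb C)$ in the unitary case. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the complexified Cartan decomposition. By Lemma 3.1 we may work with $\mathcal A$ instead of $\mathfrak A$.

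### 7.1. A bound for the length

Filter $\mathcal P_\bullet$ by the degree of the polynomial. On the associated graded module $\mathbb C[X_{\mathbb C}]$, the symbol $z'$ acts as $-2\pi\theta z$. So $\operatorname{gr}\overline{\mathcal P}_\bullet$ is a quotient of the $R$-module
$$N_\bullet=\mathbb C[Z_\bullet]^{K,\eta}.$$
Here $Z_\bullet\subset X_{\mathbb C}$ is the scheme defined by the $\mathfrak p$-valued equation
$$[x_+,x_-]+v_+w_--v_-w_+=0.\tag{7.1}$$
The ring $R$ acts through the $G_{\mathbb C}$-invariants of the pair $(z_+,z_-)$. In the unitary case $Z_\bullet$ is a chainsaw quiver scheme in the sense of [FR]. We prove what we need about it directly.

**Lemma 7.1.** *The map $Z_\bullet\to\mathbb C^n$ given by the characteristic polynomial of $x_+$ has fibres of dimension at most $\dim K+n$.*

*Proof.* There are finitely many $K$-orbits of $x_+$ with a given characteristic polynomial. Fix $x_+$, and let $\mathfrak k_0,\mathfrak p_0$ be its centralizers in $\mathfrak k,\mathfrak p$. Its orbit has dimension $\dim K-\dim\mathfrak k_0$. Equation (7.1) implies
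$$w_-\xi v_+=w_+\xi v_-\qquad(\xi\in\mathfrak p_0).\tag{7.2}$$
We use the fact that the pairs in $(\mathbb C[s]/s^a)^2$ with product zero form a set of dimension $a$.

In the linear case, $x_-$ is determined by the other variables up to $\mathfrak k_0$. Condition (7.2) reads $v_-^t\xi v_+=0$. The space $\mathbb C^n$ is an orthogonal sum of Jordan blocks $\mathbb C[s]/s^a$ of $x_+$. On each block, the components of $v_+$ and $v_-$ must have product zero. So the vectors contribute at most $n$ dimensions, as required.

In the unitary case, $x_-$ is determined up to $\mathfrak p_0$. For each eigenvalue, let $\sigma,\sigma'$ be the Jordan partitions of the two diagonal blocks of $x_+$. Put $d=\sum|\sigma_j-\sigma'_j|$, summing over all eigenvalues and all $j$. In terms of the transposed partitions,
$$\dim\mathfrak k_0-\dim\mathfrak p_0=\sum(\sigma^t_i-\sigma'^t_i)^2\ge\sum|\sigma^t_i-\sigma'^t_i|=d.$$
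Apply (7.2) to the homomorphisms, in each direction, between the Jordan blocks of sizes $\sigma_j$ and $\sigma'_j$. Each direction forces a product to vanish in $\mathbb C[s]/s^{\min(\sigma_j,\sigma_j')}$. These conditions involve disjoint sets of variables. So the vectors contribute at most $2n-2\sum\min(\sigma_j,\sigma'_j)=n+d$ dimensions. The total is at most $\dim K+n$. ∎

**Lemma 7.2.** *Each $N_\bullet$ is a finitely generated $R$-module whose support has pure dimension $2n$. It has length one at every generic point of its support.*

*In the linear case the support has $n+1$ components $C_0,\dots,C_n$. In the unitary case $N_V$ is an integral domain. Generically on $C_p$, and on the support of $N_{V_{p,q}}$, the function $s\mapsto w_+(s-x_+)^{-1}v_+$ has exactly $p$ poles.*

*Proof.* By classical invariant theory, $\mathbb C[Z_\bullet]^K$ is generated by the image of $R$ and, in the unitary case, the elements $\operatorname{tr}(J\mathbf m)$ for words $\mathbf m$ in $x_\pm$. Such a trace is either zero or a signed sum of the eigenvalues of $\mathbf m$. It is therefore integral over $R$. Since $N_\bullet$ is finite over $\mathbb C[Z_\bullet]^K$, it is finite over $R$.

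Every component of $Z_\bullet$ has dimension at least $\dim X-\dim\mathfrak p=\dim K+2n$. By Lemma 7.1, $Z_\bullet$ is a complete intersection and each component dominates $\mathbb C^n$. So the locus where $x_+$ has distinct eigenvalues is dense.

On this locus, conjugate $x_+$ by $K$ to $\operatorname{diag}(\lambda_i)$. Equation (7.1) then determines $x_-$. The only remaining equations are $v_{+,i}v_{-,i}=0$ in the linear case, and there are none in the unitary case.

Put $\beta_i=w_{+,i}v_{+,i}+w_{-,i}v_{-,i}$. The locus where all $\beta_i\ne0$ is dense and smooth. It is defined by conditions on invariants, and $K$ acts freely on it. After reordering, we have there
$$w_+(s-x_+)^{-1}v_+=\sum_{i\le p}\frac{\beta_i}{s-\lambda_i},\qquad w_-(s-x_+)^{-1}v_-=\sum_{i>p}\frac{\beta_i}{s-\lambda_i}.\tag{7.3}$$
Its quotient by $K$ is the disjoint union of the irreducible varieties
$$\{(\lambda,\beta):\lambda_i\text{ distinct},\ \beta_i\ne0\}/(S_p\times S_{n-p}).$$
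All $0\le p\le n$ occur in the linear case, and a single $p$ occurs in the unitary case. Since the action is free, $N_\bullet$ has rank one on each of these varieties. By (7.3), their disjoint union maps injectively to $\operatorname{Spec}R$. This proves the assertions about components, lengths and poles.

Finally, $Z_V$ is a complete intersection with a smooth, irreducible, dense open subset. So it is integral, and $N_V$ is a domain. ∎

**Corollary 7.3.** *The $\mathcal A$-module $\overline{\mathcal P}$ has length at most $n+1$. Each $\overline{\mathcal P}_V$ is simple, $O$ is injective on it, and $\operatorname{gr}\overline{\mathcal P}_V=N_V$.*

*Proof.* Give subquotients the induced filtrations. By Theorem 2.4, each nonzero subquotient contributes at least one to the sum of the generic lengths in Lemma 7.2. This bounds the lengths by $n+1$ and $1$.

Since $O_{\varphi_V}\ne0$, the module $\overline{\mathcal P}_V$ is simple and $O$ is injective on it. A proper graded quotient of $N_V$ has support of dimension less than $2n$, so $\operatorname{gr}\overline{\mathcal P}_V=N_V$. ∎

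### 7.2. One matching pair for each signature

Fix $V=V_{p,q}$, and put $\delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$. Define polynomials on $X$ and $X_V$ by
$$A=\det(v_+,\dots,x_+^{p-1}v_+,\,v_-,\dots,x_+^{q-1}v_-),\qquad A_V=\prod_{i\le p<j}(\lambda_j-\lambda_i).$$
In the second formula, $\lambda_1,\dots,\lambda_p$ and $\lambda_{p+1},\dots,\lambda_n$ are the eigenvalues of the two blocks of $x_+$.

**Proposition 7.4.** *There are $\Psi\in\mathcal P$ and $\Psi_V\in\mathcal P_V$ with $O_\Psi=O_{\Psi_V}$, whose leading terms are nonzero multiples of $\operatorname{disc}(x_+)A$ and $\operatorname{disc}(x_+)A_V$.*

*Proof.* On the subspace $\{x_-=0\}\subset X_\bullet$, with its Lebesgue measure $dz$, consider the finite measure
$$\rho_\bullet=\operatorname{disc}(x)\,A_\bullet(z)\,e^{\frac\pi2\operatorname{tr}x^2}\varphi_\bullet(z)\,dz.$$
The Fourier transform of the Gaussian factor in $x$ is a multiple of
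$$e^{-2\pi\operatorname{tr}x_+^2}=e^{-\pi\operatorname{tr}x^2}\,e^{-\pi(\operatorname{tr}x_+^2-\operatorname{tr}x_-^2)}.$$
Hence $\hat\rho_\bullet=e^{-\pi\operatorname{tr}x^2}\Psi_\bullet$, where $\Psi_\bullet\in\mathcal P_\bullet$ has the stated leading term. We compare the measures first, and then their Fourier transforms.

*The measures.* Where $x$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, use the coordinates $(\lambda,\beta)$ on $Q$ given by $b_j=\sum\beta_i\lambda_i^j$. Lebesgue measure on $Q$ is then $da=n!\,\delta(\lambda)^2d\lambda\,d\beta$.

Diagonalizing a real symmetric matrix gives the Jacobian $\delta(\lambda)$. For diagonal $x$ we have $\beta_i=v_iw_i$ and $\omega=\operatorname{sgn}\prod v_i$. Laplace expansion gives
$$\delta(\lambda)A=\sum_{|I|=p}e_I(\lambda)\prod_{i\in I}v_{+,i}\prod_{j\notin I}v_{-,j},\qquad e_I=\delta(\lambda_I)^2\delta(\lambda_{I^c})^2\prod_{i\in I,\,j\notin I}(\lambda_j-\lambda_i).$$
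We also have the elementary integral
$$\int_{\mathbb R^\times}(s\pm\beta/s)\,e^{-\pi(s^2+\beta^2/s^2)}\frac{ds}{s}=(1\pm\operatorname{sgn}\beta)\,e^{-2\pi|\beta|}.$$
Therefore $\pi_*(\omega\rho)$ is a nonzero multiple of
$$\delta(\lambda)^2\,e^{-\frac\pi2\sum\lambda_i^2-2\pi\sum|\beta_i|}\sum_{|I|=p}e_I(\lambda)\,\mathbf 1_I(\beta)\,d\lambda\,d\beta,\tag{7.4}$$
where $\mathbf 1_I$ is the indicator of the condition $\{i:\beta_i>0\}=I$.

On the unitary side, diagonalizing the two hermitian blocks gives the Jacobian $\delta(\lambda_I)^2\delta(\lambda_{I^c})^2$, and $\beta_i=\pm|u_i|^2$. So $\pi_*\rho_V$ is also a nonzero multiple of (7.4). The same calculations with absolute values give
$$\pi_*|\rho_\bullet|\le C\,da.\tag{7.5}$$

*The Fourier transforms.* Divide the volume form of $X_{\mathbb C}$ by an invariant volume form of $G_{\mathbb C}$. By Weyl's integration formula, the result is a constant multiple of $\delta(\lambda)^2d\lambda\,d\beta$, and hence of $da$. So Lebesgue measure on $X_\bullet^{\rm rs}$ equals $C_\bullet\,dg\,da$ for a constant $C_\bullet>0$. For $h\in C_c^\infty(X_\bullet^{\rm rs})$ we obtain
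$$\begin{aligned}C_\bullet\int_QO_h\,O_{\hat\rho_\bullet}\,da&=\int_{G_\bullet}\eta(g)\int h(gz)\hat\rho_\bullet(z)\,dz\,dg\\&=\int_{G_\bullet}\eta(g)\int\hat h(gz)\,d\rho_\bullet(z)\,dg=\int_QO_{\hat h}\;\pi_*(\omega\rho_\bullet).\end{aligned}\tag{7.6}$$
The first double integral converges absolutely, because $h$ has compact regular semisimple support and $e^{-\pi\operatorname{tr}x^2}$ is invariant. By (7.5), the second is absolutely bounded by a multiple of $\|\hat h\|_{L^1}$.

Given $\phi\in C_c^\infty(Q^{\rm rs})$, choose matching functions with compact regular semisimple support whose orbital integral is $\phi$. Theorem 2.3, together with (7.4) and (7.6), gives
$$\int\phi\,O_{\hat\rho}\,da=c\int\phi\,O_{\hat\rho_V}\,da,$$
with $c\ne0$ independent of $\phi$. Hence $O_\Psi=cO_{\Psi_V}$, and we rescale $\Psi_V$. ∎

### 7.3. Proof of Theorem C

**Parts (1) and (2).** The leading term of $\Psi_V$ is nonzero in $N_V$. By Corollary 7.3, $O_{\Psi_V}$ is nonzero and generates the simple module $O(\mathcal P_V)$. Proposition 7.4 then gives
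$$O(\mathcal P)\supset\bigoplus_VO(\mathcal P_V).$$
The right side has length $n+1$. The left side is a quotient of $\overline{\mathcal P}$, which has length at most $n+1$. So equality holds, and $O$ is injective on $\overline{\mathcal P}$.

**Part (3).** Let $T_V:\overline{\mathcal P}\to\overline{\mathcal P}_V$ be the projection, and put $d_k=(n+k^2)/2$. We first show that $T_V$ lowers degrees by $d_k$.

Let $e$ be the least integer such that $T_V$ raises degrees by at most $e$. It exists because the filtrations are good and $T_V\ne0$. The induced $R$-linear map $\operatorname{gr}T_V:N\to N_V$ is nonzero. Since $N_V$ is a domain, its support is a component of the support of $N$. Counting poles as in Lemma 7.2 shows that this component is $C_p$.

The module $N$ has generic length one along $C_p$. So $\operatorname{gr}T_V$ is nonzero on every element that is generically nonzero along $C_p$. This applies to $\operatorname{disc}(x_+)A$. Since $T_V\Psi=\Psi_V$, we conclude that
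$$e=\deg A_V-\deg A=pq-\binom p2-\binom q2-n=-d_k.$$

Next consider the weight operators
$$E_0=\pi\operatorname{tr}x^2-\square_0/2\pi,\qquad E_1=2\pi b_0-\square_1/2\pi .$$
They lie in $\mathfrak A$. They are signed sums of harmonic oscillators, so Hermite functions diagonalize them. The Gaussian $\varphi$ has weight $(n/2,0)$, and $\varphi_V$ has weight $(k^2/2,k)$. Each degree in $x_\pm$ changes the first weight by $\pm1$. Each degree in $(v_\pm,w_\pm)$ changes the second weight by $\pm1$.

The function $\Phi_{p,q}$ is the Hermite function with leading term $F_{p,q}$. It has degree $d_k$ and weight $(k^2/2,k)$. Let $V'$ have signature $(p',q')$, and put $k'=p'-q'$. Then $T_{V'}\Phi_{p,q}$ has the same weight, and has degree at most $d_k-d_{k'}=(k^2-k'^2)/2$. If it is nonzero, comparison with the weight of $\varphi_{V'}$ gives
$$\tfrac12|k^2-k'^2|+|k-k'|\le\tfrac12(k^2-k'^2).$$
This forces $k'=k$. In that case the degree is zero, so $T_V\Phi_{p,q}$ is a multiple of $\varphi_V$.

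To see that the multiple is nonzero, it suffices to check that $F_{p,q}$ is generically nonzero along $C_p$. By symmetry, assume $p\ge q$. Take $x_+=\operatorname{diag}(\lambda)$, $v_+=(1^p,0^q)$ and $v_-=(0^p,1^q)$. By (7.1), $x_-$ has zero diagonal blocks, and its entries are $(\lambda_i-\lambda_j)^{-1}$ for $i\le p<j$. Up to a nonzero constant, $F_{p,q}$ is then the determinant of the values at $\lambda_1,\dots,\lambda_p$ of the $p$ functions
$$(s-\lambda_j)^{-1}\quad(j>p),\qquad s^a\quad(0\le a<k).$$
These functions are linearly independent, so the determinant is generically nonzero. ∎
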